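# A local limit theorem for Poisson polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local limit theorem for the volume and the whole $f$-vector of the Poisson polytope in an arbitrary convex body $K\subset\mathbb R^d$. Uniformly in $K$, their joint law is close in total variation to a nondegenerate discretized Gaussian law. The same holds for the convex hull of $n$ independent uniform points.

## 1. Introduction and main results

Fix $d\ge2$ and a convex body $K\subset\mathbb R^d$ with volume $V(K)=1$. The *Poisson polytope* $\Pi_\eta$ is the convex hull of a Poisson process of intensity $\eta$ on $K$. We write $f_\ell$ for the number of $\ell$-dimensional faces.

The asymptotic theory of such hulls began with Rényi and Sulanke [18]. Bárány and Larman [2] showed that the expected missed volume is governed by the wet part of $K$. To describe it, let $v(x)$ be the least volume of $K\cap H$ over half-spaces $H\ni x$, and put
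$$N=\eta\,V\{x\in K: v(x)\le 1/\eta\}.$$
Then, with constants depending only on $d$ and for large $\eta$ (see [2] and the survey [1]),
$$c\ln^{d-1}\eta\le N\le C\eta^{(d-1)/(d+1)}.\tag{1.1}$$

Limit laws came later. Groeneboom [7] proved a central limit theorem for the number of vertices in a disc and in a polygon. Smooth bodies of any dimension were treated by Reitzner [17] and Vu [21], and polytopes by Bárány and Reitzner [3]. Pardon [14, 15] covered all planar bodies. Sharp rates are obtained in [8, 11, 20].

These theorems compare distribution functions. They do not give the probability that $\Pi_\eta$ has a prescribed $f$-vector, and they cannot detect whether some congruence classes of face numbers are preferred. The closest local information we know of concerns random convex chains in a triangle, where Gusakova and Thäle [9] represent the number of vertices as a sum of independent Bernoulli variables. Here we answer the local question for every convex body in every dimension.

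Almost surely $\Pi_\eta$ is simplicial, so its face numbers satisfy the Dehn–Sommerville equations. Put $r=\lfloor d/2\rfloor$ and define the $g$-*vector* $g=(g_1,\dots,g_r)$ by
$$\sum_{i=0}^d h_it^{d-i}=\sum_{i=0}^d f_{i-1}(t-1)^{d-i},\qquad g_i=h_i-h_{i-1},$$
where $f_{-1}=1$. The $f$-vector and the $g$-vector are integer affine functions of each other [22], and $g_1=f_0-d-1$. For a hull of at most $d$ points we set $g=0$. Let
$$Z=\bigl(\eta V(\Pi_\eta),g_1,\dots,g_r\bigr)\in\mathbb R\times\mathbb Z^r .$$
Let $\Gamma$ be the covariance matrix of $Z$, and let $\varphi$ be the Gaussian density on $\mathbb R^{r+1}$ with mean $\mathbb EZ$ and covariance $\Gamma$.

**Theorem 1.1.** *There are constants $\alpha,c,C,\eta_0>0$, depending only on $d$, such that the following holds for every convex body $K$ of volume $1$ and every $\eta\ge\eta_0$. All eigenvalues of $\Gamma$ lie in $[cN,CN]$, and for every Borel set $A\subset\mathbb R\times\mathbb Z^r$,*
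$$\Bigl|\mathbb P(Z\in A)-\sum_{k\in\mathbb Z^r}\int_{\mathbb R}\mathbf 1_A(y,k)\,\varphi(y,k)\,dy\Bigr|\le CN^{-\alpha}.$$

Individual $f$-vectors have the predicted probabilities as well. Let $\varphi_g$ and $\varphi_{g_1}$ be the marginals of $\varphi$ corresponding to $g$ and $g_1$.

**Theorem 1.2.** *Under the same assumptions,*
$$|\mathbb P(g=k)-\varphi_g(k)|\le CN^{-r/2-\alpha}\qquad\text{for all }k\in\mathbb Z^r\text{ with }k_1\ge\tfrac12\mathbb Eg_1,$$
$$|\mathbb P(g_1=k)-\varphi_{g_1}(k)|\le CN^{-1/2-\alpha}\qquad\text{for all }k\in\mathbb Z .$$

Thus every solution of the Dehn–Sommerville equations in integers within $O(\sqrt N)$ of the mean occurs with probability of order $N^{-r/2}$. No further linear relation or congruence holds, even approximately.

**Remark.** When $K$ is a polytope, the factor $N^{-\alpha}$ may be replaced by $c(K)(\ln\eta)^{-(d-1)/2+o(1)}$. This is the rate of [3], now for all coordinates jointly and in total variation. For general $K$ we do not determine the best $\alpha$, and for $d\ge4$ we have not removed the restriction on $k_1$.

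The other classical model is the convex hull $K_n$ of $n$ independent uniform points of $K$.

**Theorem 1.3.** *Theorems 1.1 and 1.2 and the Remark hold for $K_n$, with $\eta=n$ and with the mean and covariance of that model.*

Section 3 outlines the proof and says where its ideas come from.

## 2. Notation and background

From now on we dilate $K$ so that $V(K)=\eta$. Then $N=V(K(v\le1))$, where $K(v\le t)=\{x\in K:v(x)\le t\}$. We write $a\ll b$ if $|a|\le Cb$ with $C$ depending only on $d$, and $a\asymp b$ if $a\ll b\ll a$. The letters $c,C$ denote positive constants of this kind, and $\eta$ is always large.

The random set $X$ is either a Poisson process of intensity $1$ on $K$ or a sample of $\eta$ independent uniform points. We write $X(A)=|X\cap A|$, and $Z(X)$ for the vector formed by the volume and the $g$-vector of the convex hull $[X]$. In both models,
$$\mathbb E\prod_{x\in X}f(x)\le\exp\int_K(f-1)\qquad\text{for bounded }f\ge0.\tag{2.1}$$

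A *cap* is a set $C=\{x\in K:\ell_C(x)\le1\}$, where $\ell_C$ is affine and $0=\min_K\ell_C<1\le\max_K\ell_C$. For $\mu\ge1$ put $C^\mu=\{x\in K:\ell_C(x)\le\mu\}$. If $o\in K$ and $\ell_C(o)=0$, then $C^\mu\subset o+\mu(C-o)$. We use the standard estimates [3, Section 2]
$$V(C^\mu)\le\mu^dV(C),\qquad V(C^\mu)\ge\frac\mu dV(C)\ \text{ if }\mu\le\max_K\ell_C.\tag{2.2}$$

We need a version of the economic cap covering [2, 6], with ellipsoids in place of Macbeath regions. The *core* $E_C$ of a cap $C$ is its John ellipsoid shrunk by the factor $\frac12$ about its center $z_C$. So
$$z_C+2(E_C-z_C)\subset C\subset z_C+2d(E_C-z_C),\qquad V(E_C)\ge(2d)^{-d}V(C).$$
Set
$$\kappa=2d+2,\qquad\Lambda=(3\kappa)^d,\qquad\lambda=2d\kappa\Lambda .$$

**Lemma 2.1.** *Let $\ell$ be affine and nonnegative on $K$, and suppose $\ell\le a$ at some point of $E_C$. Then $\ell\le3a$ on $E_C$, and $\ell\le\kappa\mu a$ on $C^\mu$ for all $\mu\ge1$.*

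*Proof.* Let $w=\max_{E_C}\ell-\ell(z_C)$. Nonnegativity on the John ellipsoid gives $\ell(z_C)\ge2w$, while $\ell(z_C)-w\le a$. Hence $w\le a$ and $\ell(z_C)\le2a$. So $\ell\le3a$ on $E_C$ and $\ell\le\kappa a$ on $C$. Finally, use $C^\mu\subset o+\mu(C-o)$ and $\ell(o)\ge0$. ∎

For every $s=2^j\le\eta/2$, $j\in\mathbb Z$, fix a maximal family $\mathcal Q(s)$ of caps of volume $s$ with pairwise disjoint cores. Let $\mathcal Q$ be the union of these families, and let $\mathcal Q^+$ be the union of those with $s\ge1$.

A set of volume $W$ contains $\ll W/s$ cores from $\mathcal Q(s)$. We call this the *volume argument*. By Lemma 2.1, caps whose cores meet have comparable volumes. Hence every point lies in $\ll1$ cores from $\mathcal Q$.

**Lemma 2.2.** *For every cap $C$ and every $s=2^j\le\eta/2$ there is $Q\in\mathcal Q(s)$ with $C\subset Q^{\kappa\max(1,\,dV(C)/s)}$. If $V(C)\ge\Lambda s$, then also $Q^3\subset C$.*

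*Proof.* Let $C_1$ be the cap of volume $s$ parallel to $C$. By maximality, $E_{C_1}$ meets $E_Q$ for some $Q\in\mathcal Q(s)$. By (2.2), $C\subset C_1^\mu$ with $\mu=\max(1,dV(C)/s)$. Lemma 2.1 gives $C_1^\mu\subset Q^{\kappa\mu}$ and $Q^3\subset C_1^{3\kappa}$. The last cap is parallel to $C$ and has volume at most $\Lambda s$. ∎

The cores from $\mathcal Q(1)$ lie in $K(v\le1)$, so $|\mathcal Q(1)|\ll N$. Lemma 2.2 and the volume argument then give
$$|\mathcal Q(s)|\ll(s^{d-1}+s^{-1})N.\tag{2.3}$$

**Claim 2.3.** *Every cap $C$ lies in $Q^\lambda$ for some $Q\in\mathcal Q^+$ with $V(Q)>V(C)/(2\Lambda)$. Moreover, $V(Q)=1$ if $V(C)<\Lambda$, and $Q\subset C$ otherwise.*

*Proof.* Apply Lemma 2.2 with $s=1$ in the first case, and with $\Lambda s\le V(C)<2\Lambda s$ in the second. ∎

We call a fixed cap *empty* if it contains no point of $X$. Almost surely $X$ avoids the boundaries of all the caps $Q$ and $Q^3$, $Q\in\mathcal Q$.

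## 3. Plan of proof

We estimate the characteristic function of $Z$ on all of $\mathbb R\times[-\pi,\pi]^r$ and then invert it.

*Step* 1. A point very close to $\partial K$ can remove many faces at once. Its influence is measured by a weighted count $S(x)$ of the caps that contain it. In Section 4 we show that $S^2$ is uniformly integrable, whatever the shape of $K$. The main tool is an $L^2$ bound for a Laplace transform. It is classical on the half-line, and our proof uses Stein's method of analytic families [19].

*Step* 2. In Sections 5 and 6 we determine the characteristic function near the origin, following the approach to normal approximation in [12]. For a functional $F$ put $D_xF(X)=F(X\cup\{x\})-F(X)$. We use the following two facts from [13, Theorems 18.7 and 20.2].

**Theorem 3.1.** *Let $X$ be a Poisson process with finite intensity measure $m$. Let $F,G$ be square integrable functionals with $DF,DG\in L^2(\mathbb P\otimes m)$. Let $X^\rho$ be obtained by keeping each point of $X$ with probability $\rho$ and adding an independent Poisson process with intensity measure $(1-\rho)m$. Then*
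$$\operatorname{Var}F\le\int\mathbb E(D_xF)^2\,m(dx),\qquad \operatorname{Cov}(F,G)=\int_0^1\!\!\int\mathbb E\bigl[D_xF(X^\rho)\,D_xG(X)\bigr]\,m(dx)\,d\rho .$$

*Step* 3. In Section 7 we introduce *domes*, which are configurations of $d+2$ points in an otherwise empty cap. Moving two of the points changes the volume continuously and moves $g$ through a generating set of $\mathbb Z^r$. Different domes act independently. Local changes in small caps were used for variance lower bounds in [4, 17]. Deriving a local theorem from a conditionally independent part is an established method; see [5, 16].

*Step* 4. For Theorem 1.2, a shortage of domes has to be much less likely than $N^{-r/2}$. In Section 8 we show that having many vertices and few domes is exponentially unlikely. This is an analogue of Kesten's pattern theorem [10].

*Step* 5. Fourier inversion, in Section 9, gives the main theorems.

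## 4. On the overlap of caps

The four lemmas of this section are proved in Section 10.

**Lemma 4.1.** *Let $\mu\ge1$ depend only on $d$. For nonnegative numbers $a_Q$,*
$$\int_K\Bigl(\sum_{Q\in\mathcal Q}a_Q\mathbf 1_{Q^\mu}\Bigr)^2\ll\sum_{Q\in\mathcal Q}a_Q^2\,V(Q).$$

Define
$$S=\sum_{Q\in\mathcal Q^+}V(Q)^{-2d}\,\mathbf 1_{Q^\lambda},\qquad S'=\sum_{Q\in\mathcal Q^+}V(Q)^{-2d}\,\mathbf 1_{Q^{\kappa^2\lambda}}.$$
Claim 2.3 shows that $S\ge1$ on $K(v\le1)$.

**Lemma 4.2.** *We have $S'\ll S$.*

**Lemma 4.3.** *For $x\in\operatorname{int}K$ we have $S(x)\ll v(x)^{1-d}$. If $K$ is a polytope, then also $S(x)\le c(K)\ln^{d-1}(2+1/v(x))$.*

**Lemma 4.4.** *Let $Q\in\mathcal Q^+$ and $x\in Q^\lambda\cap\operatorname{int}K$. If $s=2^j\le1$ and $v(x)<(2d)^{-d}s$, then there is $R\in\mathcal Q(s)$ with $x\in R^\kappa$ and $R\subset Q^{\kappa^2\lambda}$.*

**Theorem 4.5.** *There is $\beta>0$, depending only on $d$, such that for $0<\varepsilon\le1$,*
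$$\int_KS\ll N,\qquad\int_KS^2\ll N,\qquad\int_{K(v\le\varepsilon)}S^2\ll\varepsilon^\beta N .$$

*Proof.* The first two bounds follow from (2.2), (2.3) and Lemma 4.1. For the third, let $A_j$ be the integral of $S^2$ over $K(v\le2^{-j})$, and fix $j_0$ with $2^{-j_0}<(2d)^{-d}$. For $R\in\mathcal Q$ put
$$a_R=\sum_{Q\in\mathcal Q^+}V(Q)^{-2d}\,\mathbf 1\{R\subset Q^{\kappa^2\lambda}\}.$$
On $R$ we have $a_R\le S'\ll S$.

Let $j\ge0$, $m\ge1$ and $v(x)\le2^{-j-m-j_0}$. Lemma 4.4, applied at $m$ consecutive levels, gives
$$mS(x)\le\sum_{i=j+1}^{j+m}\ \sum_{R\in\mathcal Q(2^{-i})}a_R\mathbf 1_{R^\kappa}(x).$$
The cores of these caps $R$ lie in $K(v\le2^{-j})$ and have bounded overlap. Hence, by Lemma 4.1,
$$m^2A_{j+m+j_0}\ll\sum_Ra_R^2V(R)\ll\sum_R\int_{E_R}S^2\ll A_j .$$
The constant does not depend on $m$ or $j$. So for a suitable $m=m(d)$ we have $A_{j+m+j_0}\le A_j/2$ for all $j\ge0$. Iterating proves the third bound. ∎

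## 5. Adding points

In this section $X$ may also be a sample of $m$ uniform points, where $\eta/2\le m\le2\eta$. Statements about added points $x,y$ hold for almost all $x,y$, almost surely. In particular, all points are in general position.

For $Q\in\mathcal Q^+$ put
$$\xi_Q=\mathbf 1\{V(Q)=1\text{ or }Q\text{ is empty}\}\;V(Q)\,\bigl(1+X(Q^\lambda)\bigr)^d,\qquad U(x)=\sum_{Q\in\mathcal Q^+}\xi_Q\mathbf 1_{Q^\lambda}(x).$$
The cap $Q$ is empty with probability at most $e^{-V(Q)/2}$, and $\|X(Q^\lambda)\|_{16d}\ll V(Q)$. By the Cauchy–Schwarz and Minkowski inequalities,
$$\|\xi_Q\|_8\ll e^{-cV(Q)},\qquad\|U(x)\|_8\ll S(x).\tag{5.1}$$

**Lemma 5.1.** *We have $|D_xZ(X)|+|D_xZ(X\cup\{y\})|\ll U(x)$.*

*Proof.* Let $P$ be $[X]$ or $[X\cup\{y\}]$, and suppose first that $P$ has interior points. For a facet $F$ visible from $x$, let $C_F$ be the cap beyond $F$.

When $x$ is added, every face that disappears is a face of a visible facet. Every new face is the join of $x$ with a face of a visible facet. The new volume is covered by the simplices $[F\cup\{x\}]\subset C_F$. Hence the change in $Z$ is $\ll\sum_F(1+V(C_F))$.

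The interior of $C_F$ misses $X$. So Claim 2.3 assigns to $F$ a cap $Q\in\mathcal Q^+$, empty or of volume $1$, such that $1+V(C_F)\ll V(Q)$ and $Q^\lambda$ contains $x$ and the vertices of $F$. At most $(1+X(Q^\lambda))^d$ facets are assigned to the same $Q$. This gives the bound.

If $P$ has no interior points, then $g$ does not change. The volume changes only if $P$ has exactly $d$ vertices, and then the same argument applies with $F=P$. ∎

Write $x\sim y$ if the segment $[x,y]$ misses the interior of $[X]$.

**Lemma 5.2.** *Unless $x\sim y$, we have $D_xZ(X\cup\{y\})=D_xZ(X)$. In the Poisson model,*
$$\int_K\|\mathbf 1\{x\sim y\}\|_4\,dx\ll S(y)+e^{-\eta/5}.$$

*Proof.* Suppose that $[x,y]$ meets the interior of $[X]$. Then a nonzero affine function that is nonnegative on $X$ is positive at $x$ or at $y$. Let $\mathcal L$ be a convex set of such functions, and let $\mathcal L_x,\mathcal L_y$ be its members that are positive at $x$ and at $y$. These two relatively open sets cover the connected set $\mathcal L$, so
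$$\mathbf 1\{\mathcal L\ne\emptyset\}-\mathbf 1\{\mathcal L_x\ne\emptyset\}-\mathbf 1\{\mathcal L_y\ne\emptyset\}+\mathbf 1\{\mathcal L_x\cap\mathcal L_y\ne\emptyset\}=0 .$$

First take for $\mathcal L$ the functions that are positive on $X$ and negative at a point $w$. The four terms then record whether $w$ lies outside the hulls of $X$, $X\cup\{x\}$, $X\cup\{y\}$ and $X\cup\{x,y\}$. Integrating over $w$ proves the assertion for the volume.

Next take the functions that vanish on a set $A\subset X$ of at most $d$ points and are positive on $X\setminus A$. The four terms record whether $A$ spans a face. A face containing $x$ is unaffected by $y$, since its supporting functions are positive at $y$. The same holds with $x$ and $y$ interchanged, and no face contains both. This proves the assertion for all face numbers.

If $x\sim y$ and $|X|>d$, then $x$ and $y$ lie in a cap whose interior misses $X$. By Claim 2.3,
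$$\mathbf 1\{x\sim y\}\le\mathbf 1\{|X|\le d\}+\sum_{Q\in\mathcal Q^+}\xi_Q\mathbf 1_{Q^\lambda}(x)\mathbf 1_{Q^\lambda}(y).$$
Take norms, integrate over $x$, and use (5.1). ∎

## 6. The characteristic function near the origin

For $0<\varepsilon\le1$ put
$$B=1+\sup\{S(x):v(x)>\varepsilon\},\qquad\delta=\varepsilon^\beta+B^2N^{-1/2}+\eta^{-1/(d+2)}.\tag{6.1}$$

**Lemma 6.1.** *In both models, the eigenvalues of $\Gamma$ are $\ll N$, and for all $t\in\mathbb R^{r+1}$,*
$$\bigl|\mathbb Ee^{it\cdot(Z-\mathbb EZ)}-e^{-t\cdot\Gamma t/2}\bigr|\ll(1+\sqrt N|t|)^3\,\delta .$$

*Proof in the Poisson model.* Fix a unit vector $\theta$. Put $F=\theta\cdot(Z-\mathbb EZ)$, $\sigma^2=\operatorname{Var}F$ and $\psi(\tau)=\mathbb Ee^{i\tau F}$. Theorem 3.1, Lemma 5.1 and (5.1) give $\sigma^2\ll\int S^2\ll N$.

Consider
$$Y_\rho=\int_{K(v>\varepsilon)}D_xF(X)\,D_xF(X^\rho)\,dx .$$
This is a functional of three independent Poisson processes: $X\cap X^\rho$, $X\setminus X^\rho$ and $X^\rho\setminus X$. Their intensities are at most $1$. Add a point $y$ to one of them. By Lemma 5.2, the integrand changes only if $x\sim y$ holds for $X$ or for $X^\rho$. By Lemma 5.1, the change is $\ll U(x)U^\rho(x)$, where $U^\rho$ is the function $U$ of $X^\rho$.

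Hölder's inequality with exponents $4,8,8$ shows that the change in $Y_\rho$ has $L^2$ norm $\ll B^2(S(y)+e^{-\eta/5})$. So Theorem 3.1 yields
$$\operatorname{Var}Y_\rho\ll B^4N.\tag{6.2}$$
The covariance identity and Theorem 4.5 give
$$\sigma^2=\int_0^1\mathbb EY_\rho\,d\rho+O(\varepsilon^\beta N).\tag{6.3}$$

Now apply the covariance identity to $F$ and $e^{i\tau F}$:
$$\psi'(\tau)=i\int_0^1\!\!\int_K\mathbb E\Bigl[D_xF(X^\rho)\,e^{i\tau F(X)}\bigl(e^{i\tau D_xF(X)}-1\bigr)\Bigr]dx\,d\rho .$$
Let $\tau\ge0$. On $K(v\le\varepsilon)$ use $|e^{ia}-1|\le|a|$. Elsewhere use $|e^{ia}-1-ia|\le a^2/2$ and $\int_{K(v>\varepsilon)}S^3\ll BN$. We obtain
$$\psi'(\tau)=-\tau\int_0^1\mathbb E[e^{i\tau F}Y_\rho]\,d\rho+O(\tau\varepsilon^\beta N+\tau^2BN).$$
With (6.2) and (6.3), this becomes
$$\psi'(\tau)+\sigma^2\tau\psi(\tau)\ll\tau\varepsilon^\beta N+\tau B^2\sqrt N+\tau^2BN .$$
Multiply by $e^{\sigma^2\tau^2/2}$ and integrate from $0$ to obtain the lemma. ∎

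*Proof for $n=\eta$ points.* Let $x_1,x_2,\dots$ be independent and uniform in $K$, and put $Z_m=Z(\{x_1,\dots,x_m\})$. Let $M$ be an independent Poisson variable with mean $n$. For $n/2\le a<b<2n$,
$$\mathbb E|Z_{a+1}-Z_a|^2\ll\frac1n\int S^2\ll\frac Nn,\qquad \mathbb E\,|Z_{a+1}-Z_a|\,|Z_{b+1}-Z_b|\ll\Bigl(\frac1n\int S\Bigr)^2\ll\frac{N^2}{n^2}.$$
For the second estimate, condition on $x_{a+1}$ and $x_{b+1}$. Then apply the Cauchy–Schwarz inequality and Lemma 5.1, treating $x_{a+1}$ as the extra point in the second factor.

Since $|Z_m|\ll n+m^d$, the values of $M$ outside $[n/2,2n]$ contribute $O(e^{-cn})$ to $\mathbb E|Z_M-Z_n|^2$. Hence, by (1.1),
$$\mathbb E|Z_M-Z_n|^2\ll Nn^{-1/2}+N^2n^{-1}\ll Nn^{-2/(d+2)}.$$
So the two covariance matrices differ by $O(Nn^{-1/(d+2)})$. The characteristic functions of the two centered vectors differ by $O(\sqrt N|t|\,n^{-1/(d+2)})$. The lemma now follows from the Poisson case. ∎

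## 7. Domes

Recall that $S\ge1$ on $K(v\le1)$. By Theorem 4.5 we can fix a power of two $s_1\le1/\Lambda$, depending only on $d$, such that
$$V(K(v\le\Lambda s_1))\le N/100.\tag{7.1}$$

For each $R\in\mathcal Q(s_1)$ choose affine coordinates in which $E_R$ is the unit ball $B^d$ and $R=K\cap\{x_d\ge-t_R\}$. Then $t_R\ge2$ and $R\subset2dB^d$. Volume in these coordinates differs from $V$ by a factor $\asymp1$.

Fix affinely independent points $q_1,\dots,q_d\in\frac12B^d\cap\{x_d=0\}$, and let $\gamma>0$ be a small constant depending on $d$. A *base* consists of points $b_1,\dots,b_d$ with $|b_k-q_k|<\gamma$.

For each $j=0,\dots,r$ choose probability vectors $p,p'\in\mathbb R^d$ with entries larger than $1/(2d)$, and a number $u\in(1,3)$, such that
$$\text{exactly }j\text{ of the numbers }p'_k/u-p_k\text{ are positive, and the others are negative.}$$
For $j=0$ take $p=p'$. For $j\ge1$ let $p'-p$ have these signs and take $u$ close to $1$. Let $O_j$ be a relatively open neighborhood of $(p,p',u)$ on which all these conditions persist, and put
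$$\Omega=\{(p,p',h,h'):(p,p',h'/h)\in O_0\cup\dots\cup O_r,\ \ \gamma/4<h<\gamma/3\}.$$

Given a base, a point of $\Omega$ determines a *roof*, namely the two points
$$y=\sum_kp_kb_k+he_d,\qquad y'=\sum_kp'_kb_k+h'e_d .$$
A base together with a roof is a *dome*. We write $\mathsf D$ for its convex hull. For small $\gamma$, a dome lies in $E_R$, and its $d+2$ points determine the base and the parameters.

**Claim 7.1.** *If $(p,p',h'/h)\in O_j$, then $g(\mathsf D)=(1,\dots,1,0,\dots,0)$ with $j$ ones.*

*Proof.* The affine dependence of the $d+2$ points is
$$\frac{y'}{h'}-\frac yh=\sum_k\Bigl(\frac{p'_k}{h'}-\frac{p_k}h\Bigr)b_k .$$
So their Radon partition has parts of sizes $j+1$ and $d-j+1$. For $j=0$ the hull is a simplex. Otherwise it is the direct sum of simplices of dimensions $j$ and $d-j$, and its $h$-polynomial is $(1+\dots+t^j)(1+\dots+t^{d-j})$. ∎

**Claim 7.2.** *Let $Y\subset K$ be finite, with $Y\not\subset R$, and suppose that $Y\cap R$ is a base. Let $y,y'$ be a roof, with all points in general position. If $\gamma$ is small enough, then*
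$$Z(Y\cup\{y,y'\})=Z(Y)+\bigl(V(\mathsf D),g(\mathsf D)\bigr)+z_0,$$
*where $z_0$ depends only on $d$.*

*Proof.* We first show that a nonzero affine function $\ell$ with $\ell\le0$ on the base and $\ell\ge0$ at a roof point satisfies
$$K\cap\{\ell\ge0\}\subset R.\tag{7.2}$$
Say $\ell(y)\ge0$. Since $\ell(y)=\sum p_k\ell(b_k)+h\,\partial_d\ell$, we have $\partial_d\ell>0$. Normalize so that $\partial_d\ell=1$. Then $|\ell(b_k)|\le2d\gamma$ for all $k$.

Thus $\ell-x_d$, which does not depend on $x_d$, is $O(\gamma)$ on the base and hence on $2dB^d$. For small $\gamma$ it follows that $\ell<0$ on $K\cap\{x_d=-t_R\}$. The convex set $K\cap\{\ell\ge0\}$ contains $y$ and misses this section, which proves (7.2).

Let $T$ be the simplex spanned by the base. We apply (7.2) four times.

- $T$ is a facet of $[Y]$, and the roof lies beyond it.
- The roof lies strictly beneath every other facet of $[Y]$.
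- The set $Y\setminus R$ lies strictly beneath every facet of $\mathsf D$ other than $T$.
- A facet of $[Y\cup\{y,y'\}]$ that contains a roof point is a facet of $\mathsf D$.

So the new polytope is the union of $[Y]$ and $\mathsf D$, glued along $T$. Its facets are those of the two parts, with $T$ removed. The volumes add, and the face numbers add up to constants depending only on $d$. ∎

Choose the parameters of a dome uniformly from $\Omega$. Then $V(\mathsf D)=aW$, where $a\asymp1$ depends only on $R$ and the base, and $W$ depends only on the parameters. Put $G=g(\mathsf D)$. The law of the bounded vector $(W,G)$ depends only on $d$. Let $\chi$ be its characteristic function, and put $\mathbb T=\mathbb R\times[-\pi,\pi]^r$.

**Claim 7.3.** *The covariance matrix of $(W,G)$ is nonsingular. For $t=(t_0,t')\in\mathbb T$,*
$$|\chi(t)|\le e^{-c\min(1,|t|^2)},\qquad\int_{\mathbb R}|\chi(t_0,t')|^2\,dt_0\ll1 .$$

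*Proof.* Vertical scaling gives $W=h\,w(p,p',h'/h)$ with $w\gg1$. The variable $h$ has a bounded density and is independent of $(p,p',h'/h)$. So, given $G$, the variable $W$ has a bounded density. By Claim 7.1, $G$ takes $r+1$ affinely independent values, whose differences generate $\mathbb Z^r$.

It follows that the covariance matrix is nonsingular and that $|\chi|<1$ on $\mathbb T\setminus\{0\}$. By the Riemann–Lebesgue lemma, $\chi\to0$ as $|t_0|\to\infty$, uniformly in $t'$. A Taylor expansion at $0$ and compactness give the first bound. The second is Plancherel's theorem. ∎

Let $J$ be the set of caps $R\in\mathcal Q(s_1)$ for which $X\cap E_R$ is a dome. The roofs of these domes are the *roof points* of $X$. Let $I$ be the set of $R\in J$ such that every point of $X\cap R^3$ is a roof point or belongs to the base in $E_R$. The set $I$ is determined by $J$ and the points that are not roof points.

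Let $\mathcal F$ be the $\sigma$-field generated by $J$ and all points of $X$ except the roofs belonging to $I$.

**Lemma 7.4.** *On the event $|I|\ge2$,*
$$Z=Z_*+\sum_{R\in I}(a_RW_R,G_R),$$
*where $Z_*$ and the numbers $a_R\asymp1$ are $\mathcal F$-measurable. Given $\mathcal F$, the vectors $(W_R,G_R)$ are independent copies of $(W,G)$.*

*Proof.* The cores are disjoint. In both models, given the points outside the cores and the number of points in each core, the points in the cores are independent and uniform. So, given $\mathcal F$, the parameters of the roofs belonging to $I$ are independent and uniform on $\Omega$.

Let $R\in I$ and $R_1\in J\setminus\{R\}$. If $E_{R_1}$ met $R$, Lemma 2.1 would put the base of $R_1$ into $R^3$, contrary to the definition of $I$. Hence $X\cap R$ is exactly the dome in $E_R$. Now remove the roofs belonging to $I$, and put them back one at a time using Claim 7.2. ∎

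## 8. Counting domes

**Theorem 8.1.** *There is $c_1>0$, depending only on $d$, such that in both models*
$$\mathbb P\bigl(g_1\ge N/8,\ |I|<c_1N\bigr)\ll e^{-cN}.$$

Let $\mathcal A$ be the set of $R\in\mathcal Q(s_1)$ for which $R^3$ is empty. The theorem follows from the next two claims.

**Claim 8.2.** *There is $c_2>0$ such that $\mathbb P(g_1\ge N/8,\ |\mathcal A|<c_2N)\ll e^{-cN}$.*

*Proof.* Let $L\ge\Lambda$ be a large constant. Let $\mathcal B$ be the set of empty caps $Q\in\mathcal Q^+$ with $V(Q)>L/(2\Lambda)$, and put $\omega=\kappa dL/s_1$.

Every vertex of $[X]$ lies in a cap $C$ whose interior misses $X$. We distinguish the cases $V(C)<\Lambda s_1$, $\Lambda s_1\le V(C)\le L$ and $V(C)>L$. By Lemma 2.2 and Claim 2.3, the vertex lies in the corresponding one of the sets
$$K(v\le\Lambda s_1),\qquad\bigcup_{R\in\mathcal A}R^\omega,\qquad\bigcup_{Q\in\mathcal B}Q^\lambda .$$
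If $g_1\ge N/8$, one of them contains at least $N/24$ points of $X$.

For the first set, (2.1) and (7.1) bound this probability by $\exp((e-1)N/100-N/24)\le e^{-cN}$.

For the third set, fix a possible value $\mathcal B_0$ of $\mathcal B$, and put $w=\sum_{Q\in\mathcal B_0}V(Q)$. The cores have bounded overlap, so the union of the caps in $\mathcal B_0$ has volume at least $c_3w$. The union of the caps $Q^\lambda$ has volume at most $\lambda^dw$. Choose $\tau>0$ with $(e^\tau-1)\lambda^d=c_3/2$.

Apply (2.1) with $f=0$ on the first union, $f=e^\tau$ on the rest of the second, and $f=1$ elsewhere. The probability that the first union is empty and the second contains at least $N/24$ points is at most $\exp(-c_3w/2-\tau N/24)$. Summing over $\mathcal B_0$ gives at most
$$e^{-\tau N/24}\prod_{V(Q)>L/(2\Lambda)}\bigl(1+e^{-c_3V(Q)/2}\bigr).$$
By (2.3), this is at most $e^{-\tau N/48}$ if $L$ is large enough. Fix such an $L$.

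For the second set, note that $|\mathcal Q(s_1)|\le CN$. So there are at most $(eC/c_2)^{c_2N}$ families with fewer than $c_2N$ members. For each of them, the union of the caps $R^\omega$ has volume at most $c_2\omega^dN$. By (2.1), the total probability is at most
$$\exp\bigl(c_2N\ln(eC/c_2)+(e-1)c_2\omega^dN-N/24\bigr).$$
This is at most $e^{-cN}$ for small $c_2$. ∎

**Claim 8.3.** *There is $c_1>0$ such that $\mathbb P(|\mathcal A|\ge c_2N,\ |I|<c_1N)\ll e^{-cN}$.*

*Proof.* Let $R,R_1\in\mathcal Q(s_1)$. If $E_{R_1}$ meets $R^3$, then $R_1\subset R^{3\kappa}$ by Lemma 2.1. By the volume argument, this happens for $\ll1$ caps $R_1$ when $R$ is fixed. A directed graph of out-degree at most $m$ can be properly colored with $2m+1$ colors. So $\mathcal Q(s_1)$ splits into $\ll1$ classes such that $E_{R_1}\cap R^3=\emptyset$ for distinct $R,R_1$ in the same class.

For a class $\mathcal K$ put
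$$\mathcal A_{\mathcal K}=\{R\in\mathcal K:X\cap(R^3\setminus E_R)=\emptyset\}.$$
Then $\mathcal A\cap\mathcal K\subset\mathcal A_{\mathcal K}$ and $\mathcal A_{\mathcal K}\cap J\subset I$. If $|\mathcal A|\ge c_2N$, then $|\mathcal A_{\mathcal K}|\ge c_4N$ for some class. It therefore suffices to show, for each class, that
$$\mathbb P\bigl(|\mathcal A_{\mathcal K}|\ge c_4N,\ |\mathcal A_{\mathcal K}\cap J|<c_1N\bigr)\ll e^{-cN}.\tag{8.1}$$

The set $\mathcal A_{\mathcal K}$ is determined by the points outside the cores of $\mathcal K$. In the Poisson model, given these points, the caps of $\mathcal K$ belong to $J$ independently, each with probability $\gg1$. So (8.1) follows from Chernoff's bound when $c_1$ is small.

The event in (8.1) depends only on the points in $\bigcup_{R\in\mathcal K}R^3$. This set has volume $a\ll N$, so $a\le\eta/2$ by (1.1). On it, the law of the sample of $\eta$ points has a density with respect to the Poisson law. At a configuration of $j$ points this density equals
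$$\frac{\mathbb P(\operatorname{Poisson}(\eta-a)=\eta-j)}{\mathbb P(\operatorname{Poisson}(\eta)=\eta)},$$
which is $\ll1$ by Stirling's formula. So (8.1) holds in both models. ∎

## 9. Proof of the main theorems

We treat the two models together. A point of $X$ lying in $K(v\le1)$ is a vertex with probability at least $1/e$. Hence $\mathbb Eg_1\ge N/e-d-1\ge N/4$.

Let $\mathcal G$ be the event $|I|\ge c_1N$. It belongs to $\mathcal F$. Since $\operatorname{Var}g_1\ll N$, Chebyshev's inequality and Theorem 8.1 give
$$\mathbb P(\mathcal G^c)\ll1/N.\tag{9.1}$$

*Proof of Theorem 1.1.* By Lemma 7.4 and Claim 7.3,
$$t\cdot\Gamma t\ge\mathbb E\bigl[\mathbf 1_{\mathcal G}\operatorname{Var}(t\cdot Z\mid\mathcal F)\bigr]\gg N|t|^2 .$$
Together with Lemma 6.1, this proves the statement about $\Gamma$.

Put $\Psi(t)=\mathbb E[\mathbf 1_{\mathcal G}\,e^{it\cdot(Z-\mathbb EZ)}]$. By Lemma 7.4,
$$|\Psi(t)|\le\mathbb E\Bigl[\mathbf 1_{\mathcal G}\prod_{R\in I}|\chi(a_Rt_0,t')|\Bigr].$$
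Let $t\in\mathbb T$ and $|t|\ge t_*:=N^{-1/2}\ln N$. By Claim 7.3, the product of all but two of the factors is at most $e^{-c\ln^2N}$. By the Cauchy–Schwarz inequality, the product of the other two has integral $\ll1$ over $\mathbb T$. Hence
$$\int_{\mathbb T\cap\{|t|\ge t_*\}}|\Psi(t)|\,dt\ll e^{-c\ln^2N}.\tag{9.2}$$
The same bound holds for the integral of $e^{-t\cdot\Gamma t/2}$ over $\{t\in\mathbb R^{r+1}:|t|\ge t_*\}$. For $|t|\le t_*$, Lemma 6.1 and (9.1) give
$$|\Psi(t)-e^{-t\cdot\Gamma t/2}|\ll\delta\ln^3N.\tag{9.3}$$

Equip $\mathbb R\times\mathbb Z^r$ with the product of Lebesgue and counting measure. Since $\Psi$ is integrable on $\mathbb T$, the measure $A\mapsto\mathbb P(\{Z\in A\}\cap\mathcal G)$ has a density $q$ given by Fourier inversion. By (9.2) and (9.3),
$$\sup|q-\varphi|\ll N^{-(r+1)/2}\,\delta\ln^{r+4}N .$$

The set $\{|z-\mathbb EZ|\le\sqrt N\ln N\}$ has measure $\ll(\sqrt N\ln N)^{r+1}$, and $\varphi$ has mass $\ll1/N$ outside it. Therefore, for every Borel set $A$,
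$$\mathbb P(Z\in A)\ge\int_A\varphi-O(\delta\ln^{2r+5}N).$$
By Poisson summation, the total mass of $\varphi$ on $\mathbb R\times\mathbb Z^r$ is $1+O(e^{-cN})$. Applying the last inequality to the complement of $A$ gives the matching upper bound.

It remains to choose $\varepsilon$ in (6.1). Take $\varepsilon=N^{-1/(8d)}$. Lemma 4.3 gives $B^2\ll N^{1/4}$. Since $N\le\eta$, we get $\delta\ll N^{-2\alpha}$ for some $\alpha=\alpha(d)\in(0,\frac14]$. This proves the theorem. ∎

*Proof of Theorem 1.2.* Put $t_0=0$. Then (9.3) still holds, and $|\Psi|\le e^{-c\ln^2N}$ for $t'\in[-\pi,\pi]^r$ with $|t'|\ge t_*$. Inversion on $[-\pi,\pi]^r$ gives
$$|\mathbb P(\{g=k\}\cap\mathcal G)-\varphi_g(k)|\ll N^{-r/2}\,\delta\ln^{r+3}N\qquad\text{for all }k\in\mathbb Z^r .$$
If $k_1\ge\frac12\mathbb Eg_1$, then $k_1\ge N/8$, and Theorem 8.1 gives $\mathbb P(\{g=k\}\cap\mathcal G^c)\ll e^{-cN}$. This proves the first estimate.

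For the second, invert in the variable belonging to $g_1$ alone, and bound the contribution of $\mathcal G^c$ by (9.1). ∎

If $K$ is a polytope, take $\varepsilon=N^{-1/\beta}$ instead. The second part of Lemma 4.3 gives $B\le c(K)\ln^{d-1}N$. In this case $N$ has order $\ln^{d-1}\eta$ [3, Theorem 2.7], so
$$\delta\le c(K)N^{-1/2}\ln^{2d-2}N .$$
This proves the Remark. Every step applied to both models, so Theorem 1.3 is proved as well.

## 10. Proofs of the auxiliary lemmas

For $\theta\in\mathbb R^d$ and $x\in K$ put $\ell_\theta(x)=\max_{y\in K}\theta\cdot y-\theta\cdot x\ge0$.

**Claim 10.1.** *For every $f\in L^2(K)$,*
$$\int_{\mathbb R^d}\Bigl|\int_Ke^{-\ell_\theta(x)}f(x)\,dx\Bigr|^2d\theta\le(2\pi)^d\int_K|f|^2 .$$

*Proof.* Let $w\in L^2(\mathbb R^d)$ have compact support, and put
$$A(z)=\int\!\!\int_Ke^{-z\ell_\theta(x)}f(x)w(\theta)\,dx\,d\theta .$$
This function is entire, and it is bounded on $\operatorname{Re}z\ge0$ because $\ell_\theta\ge0$. For $z=iy$, the inner integral is a Fourier transform of $f$ at $y\theta$, multiplied by a number of modulus $1$. By Plancherel's theorem,
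$$|y|^{d/2}|A(iy)|\le(2\pi)^{d/2}\|f\|_2\|w\|_2 .$$
The function $z^{d/2}A(z)$ grows at most polynomially in the right half-plane. By the Phragmén–Lindelöf principle, it obeys the same bound at $z=1$. Now take the supremum over $w$. ∎

*Proof of Lemma 4.1.* By duality it suffices to show, for $f\ge0$, that
$$\sum_{Q\in\mathcal Q}\frac1{V(Q)}\Bigl(\int_{Q^\mu}f\Bigr)^2\ll\int_Kf^2.\tag{10.1}$$
Write $\ell_Q=\ell_{\theta_Q}$ and put
$$\Theta_Q=\theta_Q+\frac1{16d}(E_Q-z_Q)^\circ,$$
where $^\circ$ denotes the polar body. Then $V(\Theta_Q)\asymp1/V(Q)$.

Let $\theta=\theta_Q+\zeta\in\Theta_Q$, and let $o\in K$ satisfy $\ell_Q(o)=0$. For $x\in K$ put $m(x)=\max(1,\ell_Q(x))$. Then
$$(x-o)/m(x)\in Q-Q\subset4d(E_Q-z_Q),$$
so $|\zeta\cdot(x-o)|\le m(x)/4$. The function $\ell_Q(x)-\zeta\cdot(x-o)$ differs from $\ell_\theta$ by a constant, and its minimum on $K$ lies in $[-\frac14,0]$. Hence
$$\ell_Q-m/4\le\ell_\theta\le2m\qquad\text{on }K.\tag{10.2}$$

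Put $C_\theta=K\cap\{\ell_\theta\le1\}$. By (10.2), $C_\theta\subset Q^2$ and $Q\subset K\cap\{\ell_\theta\le2\}$. The last set has volume at most $2^dV(C_\theta)$, so $V(Q)\asymp V(C_\theta)$. By the volume argument, each $\theta$ lies in $\ll1$ of the sets $\Theta_Q$.

Also by (10.2), for $\theta\in\Theta_Q$,
$$\int_{Q^\mu}f\le e^{2\mu}\int_Ke^{-\ell_\theta}f .$$
Square this, integrate over $\Theta_Q$, and sum over $Q$. Claim 10.1 then gives (10.1). ∎

*Proof of Lemma 4.2.* Let $Q\in\mathcal Q^+$ and $C=Q^{\kappa^2\lambda}$. Let $s$ be the largest power of two not exceeding $\min(V(C),\eta/2)$. Then $V(Q)\le s\ll V(Q)$ and $V(C)\le4s$. By Lemma 2.2,
$$C\subset Q_1^{4d\kappa}\subset Q_1^\lambda\qquad\text{for some }Q_1\in\mathcal Q(s).$$
By the volume argument, each $Q_1$ arises from $\ll1$ caps $Q$. The weights of $Q$ and $Q_1$ are comparable, so $S'\ll S$. ∎

*Proof of Lemma 4.3.* Let $M=(K-x)\cap(x-K)$ and $u=V(M)$. We first recall why $v(x)\le d^du$; compare [2].

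Let $\theta$ be the centroid of $(K-x)^\circ$. For every $\theta'\in(K-x)^\circ$, the point $\theta-(\theta'-\theta)/d$ also lies in $(K-x)^\circ$. So if $y\in K$ and $\theta\cdot(y-x)\ge0$, then $\theta'\cdot(y-x)\ge-d$ for all such $\theta'$. This means that $y-x\in dM$. Hence a cap containing $x$ lies in $x+dM$, and $v(x)\le d^du$.

Now let $Q\in\mathcal Q(s)$ and $x\in Q^\lambda$. Then $x+M\subset Q^{2\lambda}$. Suppose that $y\in Q$ and that $y-x$ has norm $t$ with respect to $M$. Consider the cone with apex $y$ over the central section of $x+M$ that is parallel to a supporting hyperplane at $x+(y-x)/t$. This cone has volume at least $tu/(2d)$ and lies in $Q^{2\lambda}$. So $t\ll s/u$, that is, $Q\subset x+C(s/u)M$.

By the volume argument, there are $\ll(s/u)^{d-1}$ such caps $Q$. Summing over $s$ gives $S(x)\ll u^{1-d}\ll v(x)^{1-d}$.

Finally, let $K$ be a polytope with $F(K)$ flags. By [3, Lemma 4.1], for $T\ge2v(x)$ the union of all caps that contain $x$ and have volume less than $T$ has volume
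$$\ll F(K)\,T\ln^{d-1}(T/v(x)).$$
If $x\in Q^\lambda$ for some $Q\in\mathcal Q(s)$, this applies with $T=2\lambda^ds$. The volume argument then bounds the number of such $Q$ by $CF(K)\ln^{d-1}(T/v(x))$. Summing over $s$ gives the second estimate. ∎

*Proof of Lemma 4.4.* We first find a cap $C\ni x$ of volume $s$ whose core meets $Q^\lambda$. Let $C_0$ be a cap of volume $v(x)$ with $x$ on its bounding hyperplane. Let $C_1\subset Q^\lambda$ be the cap parallel to $Q$ with $x$ on its bounding hyperplane.

If $V(C_1)\le s$, let $C$ be the parallel cap of volume $s$. It contains $x$ and lies in $Q$.

Otherwise, turn the half-space about $x$ from that of $C_0$ to that of $C_1$, moving its normal along a shortest arc. Every intermediate cap lies in $C_0\cup C_1$, and by continuity one of them, $C$, has volume $s$. Since
$$V(E_C)\ge(2d)^{-d}s>V(C_0),$$
the core $E_C$ meets $C_1\subset Q^\lambda$.

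In both cases Lemma 2.1 gives $C\subset Q^{\kappa\lambda}$. Choose $R\in\mathcal Q(s)$ whose core meets $E_C$. Two more applications of Lemma 2.1 give $x\in C\subset R^\kappa$ and $R\subset Q^{\kappa^2\lambda}$. ∎
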